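# The induced removal lemma needs a tower of height Θ(1/ε)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a fixed graph $H$ for which the induced removal lemma requires a tower of twos of height $\Omega(1/\varepsilon)$, and we prove that height $O_H(1/\varepsilon)$ suffices for every $H$. The previous bounds were a quasi-polynomial lower bound and a tower of polynomial height. Consequently, testing whether a graph avoids one fixed induced subgraph can require a tower-type number of queries, even adaptively and with two-sided error. The same tower governs the relation between cut distance and edit distance in the Lovász–Szegedy characterization of testability.

## 1. Introduction

Write $|G|$ for the number of vertices of a graph $G$. An *induced copy* of $H$ in $G$ is an injection $V(H)\to V(G)$ preserving adjacency and non-adjacency. We call $G$ *$\varepsilon$-far* from induced-$H$-free if at least $\varepsilon|G|^2$ pairs must be changed to obtain a graph with no such copy. For $|H|\ge2$, put
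$$\delta_H(\varepsilon)=\inf\left\{\frac{\#\{\text{induced copies of $H$ in $G$}\}}{|G|^{|H|}}:\ G\text{ is $\varepsilon$-far from induced-$H$-free}\right\}.$$
Let $\operatorname{tw}(0)=1$, $\operatorname{tw}(j+1)=2^{\operatorname{tw}(j)}$ and $\operatorname{tw}(x)=\operatorname{tw}(\lfloor x\rfloor)$.

The induced removal lemma of Alon, Fischer, Krivelevich and M. Szegedy [1] says that $\delta_H(\varepsilon)>0$. It is the basic case of the Alon–Shapira theorem that hereditary properties are testable [3]. Lovász and B. Szegedy [14] explained such theorems by compactness. They showed that a graphon property is testable exactly when being close to it in cut distance implies being close to it in edit distance. These proofs rest on forms of the regularity lemma, whose bounds are necessarily of tower type [10]. A central question has been whether testing itself requires such bounds.

### Previous results

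* **Upper bounds.** The proof in [1] gives a wowzer-type bound on $1/\delta_H(\varepsilon)$. Conlon and Fox [5] improved this to a tower of height polynomial in $1/\varepsilon$. For non-induced removal, Fox [8] obtained height $O_H(\log(1/\varepsilon))$. Conlon and Fox asked whether logarithmic height also suffices in the induced case. Sapir and Shapira [17] proved that it does for host graphs of density $O(\varepsilon)$.
* **Lower bounds.** For a fixed graph, the best lower bound was $(1/\varepsilon)^{\Omega(\log(1/\varepsilon))}$, obtained from Behrend's construction [16, 2]. See the surveys [6, 9]. Arbitrarily fast growth is possible with infinitely many forbidden subgraphs [4].
* **Ordered matrices.** A recent construction of OpenAI [15] shows that removal is not polynomial for ordered binary matrices. Wang [20] obtains a lower bound $\exp(\Omega(\varepsilon^{-1/2}))$ for a $4\times4$ pattern. These constructions use the row and column orders, which cannot be edited.

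### New results

**Theorem 1.**

(a) There are a graph $H$ and a constant $c>0$ such that $1/\delta_H(\varepsilon)\ge\operatorname{tw}(c/\varepsilon)$ for all sufficiently small $\varepsilon$.

(b) For every graph $H$ there is a constant $C$ such that $1/\delta_H(\varepsilon)\le\operatorname{tw}(C/\varepsilon)$ for all $0<\varepsilon<1$.

This determines the tower height in the induced removal lemma up to a constant factor, and answers the question of Conlon and Fox negatively. In the next two statements, $H$ is the graph from part (a).

**Theorem 2.** The query complexity of $\varepsilon$-testing induced-$H$-freeness in the dense graph model is $\operatorname{tw}(\Theta(1/\varepsilon))$. The lower bound holds for adaptive testers with two-sided error that know the number of vertices.

Let $\mathcal R_H$ be the set of graphons in which $H$ has induced density zero. By [14], for every $\varepsilon>0$ there is an $\varepsilon'>0$ such that $d_\square(W,\mathcal R_H)<\varepsilon'$ implies $d_1(W,\mathcal R_H)<\varepsilon$.

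**Corollary 3.** The largest such $\varepsilon'$ is $1/\operatorname{tw}(\Theta(1/\varepsilon))$.

Our graph $H$ is large. The argument uses non-edges essentially and gives no new bound for triangle removal.

### The idea

Each vertex carries data at $k$ levels. The data at level $t$ lie in a prime field $\mathbb F_{p_t}$, with $p_{t+1}>2^{p_t}$. About a $1/k$ fraction of the pairs is assigned to each level.

Suppose that we edit a much smaller fraction of the pairs and create no new induced subgraph of bounded size. We show inductively that bounded configurations in the edited graph still certify equalities between data at level $t$. The induction has three steps.

1. Certificates for equality give certificates for arithmetic in $\mathbb F_{p_t}$.
2. Data at level $t+1$ are stored as codewords indexed by $\mathbb F_{p_t}$. Arithmetic identifies the parity checks, which force the codewords to survive the edits.
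3. Arithmetic also identifies the successor of an index. The rule "words that agree before position $i$ and at position $i$ agree through position $i$" then forces the edges recording equality at level $t+1$ to survive, although these edges are extremely sparse.

A certificate for equality at the last level is a bounded configuration of tower-small density that no small edit can eliminate.

Propagation along a long chain of local implications, and the use of marker vertices to merge several rules into one pattern, appear in [15, 20]. We also use expander codes [19, 18] and the random self-reducibility of polynomials [13]. The upper bound combines the cylinder argument of [5] with the entropy function used in [8].

## 2. Two tools

### 2.1. Codes whose checks do not depend on the field

We use one standard consequence of Selberg's theorem; see [12, §2]. There is an absolute constant $c_0>0$ such that, for every prime $p$, the 3-regular multigraph on $\mathbb F_p$ joining $i$ to $i+1$, $i-1$ and $i^{-1}$ has second largest eigenvalue at most $3-c_0$. Here $0^{-1}=0$.

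Consider these three maps together with three copies of the identity. Fix $\ell\ge2$ with $(1-c_0/6)^\ell\le1/8$, and put $\Delta=6^\ell$. Let $\pi_1,\dots,\pi_\Delta$ be all words of length $\ell$ in the six maps. Each word defines a permutation of every prime field. The eigenvalue bound gives, for $S,T\subseteq\mathbb F_p$,
$$\#\{(i,j):i\in T,\ \pi_j(i)\in S\}\le\Delta\left(\frac{|S||T|}{p}+\frac18\sqrt{|S||T|}\right).\tag{1}$$

Put $Q=2^\Delta$ and $\Sigma=\mathbb F_Q^\Delta$, and identify $\Sigma$ with $\{0,1\}^s$, where $s=\Delta^2$. Let $\mathrm{RS}\subseteq\Sigma$ be a Reed–Solomon code of dimension $3\Delta/4$. Its nonzero words have more than $\Delta/4$ nonzero entries.

A word $z\in\Sigma^{\mathbb F_p}$ *passes the check at $i$* if
$$z_i\in\mathrm{RS}\qquad\text{and}\qquad\big(z_{\pi_j(i)}[j]\big)_{j=1}^{\Delta}\in\mathrm{RS}.\tag{2}$$
Let $\mathcal C_p$ be the set of words that pass all checks.

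**Lemma 4.** We have $|\mathcal C_p|\ge2^{p+1}$, and distinct words of $\mathcal C_p$ differ in at least $p/8$ positions.

*Proof.* The code is $\mathbb F_Q$-linear of dimension at least $\Delta p-2p\Delta/4=\Delta p/2$. This gives the first claim.

Let $z$ be a nonzero codeword. Let $S$ and $T$ be the sets of $i$ for which the first and second vectors in (2), respectively, are nonzero. Put $M=\max(|S|,|T|)$. The number of nonzero entries $z_i[j]$ is at least $\Delta M/4$ and at most the left side of (1). Hence $M/4\le|S|M/p+M/8$, so $|S|\ge p/8$. ∎

### 2.2. Paths with prescribed dot products

The first lemma is a standard character estimate; compare [11].

**Lemma 5.** Let $q>256$ be prime and let $A,B\subseteq\mathbb F_q^5$.

(a) If $|A|,|B|\ge q^4/16$, then every element of $\mathbb F_q$ equals $u\cdot v$ for some $u\in A$ and $v\in B$.

(b) Let $E(A)$ be the set of $u\in\mathbb F_q^5$ such that $|\{v\in A:u\cdot v=i\}|<q^4/4$ for some $i$. If $|A|\ge q^5/2$, then $|E(A)|\le8q^3$.

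*Proof.* For a nontrivial additive character $\chi$, the matrix $(\chi(u\cdot v))_{u,v}$ has operator norm $q^{5/2}$. Expanding in characters gives
$$\Big|\#\{(u,v)\in A\times B:u\cdot v=i\}-|A||B|/q\Big|\le\sqrt{q^5|A||B|}.$$
The count is positive when $|A||B|>q^7$, which proves (a).

For (b), let $B$ be the set of vectors that fail for a given $i$. Then $|A||B|/(2q)\le\sqrt{q^5|A||B|}$, so $|B|\le8q^2$. Sum over $i$. ∎

For primes $p\ge k>256$, let $\Omega=\mathbb F_k^5\times\mathbb F_p^5$, and write
$$[(\rho,u),(\rho',u')]=(\rho\cdot\rho',\,u\cdot u').$$

**Lemma 6.** Let $t\in\mathbb F_k$, and let $D\subseteq\Omega$ have density at least $3/4$. There is an *exceptional set* $X\subseteq\Omega$ of density at most $24/k^2$ such that the following hold for all $i\in\mathbb F_p$ and all $\omega,\omega'\in\Omega\setminus X$.

(a) At least $|\Omega|/(256kp)$ points $\nu\in D\setminus X$ satisfy $[\omega,\nu]=(t,i)$.

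(b) There are $\nu,\nu'\in D\setminus X$ with $[\omega,\nu]=[\nu,\nu']=[\omega',\nu']=(t,i)$.

*Proof.* Put $D_\rho=\{u:(\rho,u)\in D\}$ and $R=\{\rho:|D_\rho|\ge p^5/2\}$. Then $|R|\ge k^5/2$. For $\rho\notin E(R)$, the set
$$R_\rho=\{\rho'\in R\setminus E(R):\rho\cdot\rho'=t\}$$
has at least $k^4/4-8k^3\ge k^4/8$ elements.

Let $X_\rho$ be the set of $u$ that lie in $E(D_{\rho'})$ for more than half of the $\rho'\in R_\rho$. By Lemma 5(b), $|X_\rho|\le16p^3$. Let $X$ consist of the points $(\rho,u)$ with $\rho\in E(R)$ or $u\in X_\rho$. Its density is at most $8/k^2+16/p^2\le24/k^2$.

For $\omega=(\rho,u)\notin X$, the set $N(\omega)=\{\rho'\in R_\rho:u\notin E(D_{\rho'})\}$ has at least $k^4/16$ elements. For each $\rho'\in N(\omega)$, the set
$$A(\omega,\rho')=\{u'\in D_{\rho'}\setminus X_{\rho'}:u\cdot u'=i\}$$
has at least $p^4/4-16p^3\ge p^4/16$ elements. This proves (a).

For (b), use Lemma 5(a) to choose $\rho_1\in N(\omega)$ and $\rho_2\in N(\omega')$ with $\rho_1\cdot\rho_2=t$. Use it again to choose $u_1\in A(\omega,\rho_1)$ and $u_2\in A(\omega',\rho_2)$ with $u_1\cdot u_2=i$. Take $\nu=(\rho_1,u_1)$ and $\nu'=(\rho_2,u_2)$. ∎

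## 3. The construction

We first work with *sorted graphs*, in which every vertex has a *sort* from a fixed finite set. Section 5 removes the sorts.

A *model* of a sorted graph $F$ in a sorted graph $G$ is a map $V(F)\to V(G)$ that preserves sorts, adjacency and non-adjacency. It need not be injective. Let $\operatorname{dens}(F,G)$ be the probability that a uniformly random sort-preserving map is a model. Two vertices are *twins* if they have the same sort and the same open neighbourhood.

Let $G'$ be a graph on a subset of $V(G)$, with the inherited sorts. A pair of vertices of $G$ is *damaged* if it is not contained in $V(G')$, or if its adjacency differs in $G$ and $G'$.

**Proposition 7.** There are a finite set $\mathcal S$ of sorts and constants $h,\eta>0$ with the following property. For every sufficiently large prime $k$, there are arbitrarily large $n$ and sorted graphs $G$ such that:

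* every sort is an independent set of size $n$;
* every $G'$ with at most $\eta n^2/k$ damaged pairs has a twin-free induced subgraph $F$ with $|F|\le h$ and $\operatorname{dens}(F,G)\le1/\operatorname{tw}(k)$.

We define $G$ here and prove the proposition in Section 4.

### Registers

Split the variables $\xi_1,\dots,\xi_{20}$ into four vectors of length five. Let $I$ be the dot product of the first two and $I'$ the dot product of the last two. Put
$$\mathcal P=\{I,\quad I+1,\quad I-I',\quad I+1-I',\quad II'-1\}.$$
The set $\mathcal R$ of *registers* consists of the following integer polynomials in $\xi_1,\dots,\xi_{21}$:

* the variables $\xi_1,\dots,\xi_{21}$;
* $\xi_1+j\xi_2$ for $1\le j\le5$;
* $\Lambda=\sum_{j=1}^5(-1)^{j+1}\binom5j\xi_j$;
* $P+\xi_{21}$ for $P\in\mathcal P$.

We write $e$ for the register $\xi_1$.

### Types and main sorts

The *types* are the symbols $\mathrm{Read}(f,j)$, $\mathrm{Pre}(f,g)$ and $\mathrm{Eq}(f,g)$, where $f,g\in\mathcal R$ and $1\le j\le s$.

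Fix a tournament on $r$ *main sorts*, with a type on each arc, satisfying the following condition.

> For any two distinct sorts and any two types, there is a third sort that receives arcs of these respective types from them.

A random choice works when $r$ is a sufficiently large constant. Indeed, there are $O(r^2)$ requirements, and each fails with probability exponentially small in $r$.

An ordered pair of vertices $(x,y)$ has type $\tau$ if there is an arc of type $\tau$ from the sort of $x$ to the sort of $y$. We will use this consequence of the condition.

**(S)** Given the sorts of $x$ and $y$, one can choose sorts for $w$ and $w'$ so that $(x,w)$, $(w,w')$ and $(y,w')$ have any three prescribed types.

To see this, first choose a suitable sort for $w$ that differs from the sort of $y$. Then choose the sort of $w'$.

### Main vertices

Put $p_*=p_0=k$. For $0\le t\le k-2$, choose a prime $p_{t+1}$ between $2^{p_t}$ and $2^{p_t+1}$. Then $p_{k-1}\ge\operatorname{tw}(k)$. By Lemma 4, we may fix injections
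$$\mathrm{Enc}_t:\mathbb F_{p_{t+1}}\to\mathcal C_{p_t}.$$
We identify $\mathbb F_p$ with $\{0,\dots,p-1\}$ when convenient.

A main vertex $x$ carries *blocks* $x_t\in\mathbb F_{p_t}^{21}$ for $t\in\{*,0,\dots,k-1\}$. Each main sort has $n$ vertices, and every possible sequence of blocks occurs equally often in it. Here $n$ is any sufficiently divisible integer.

The *address* $\bar x_t$ consists of the first five coordinates of $x_t$. Put
$$I_t(x,y)=\bar x_t\cdot\bar y_t,\qquad z_t(x,f)=\mathrm{Enc}_t(f(x_{t+1})),$$
where the second definition is for $0\le t\le k-2$ and $f\in\mathcal R$. The *level* of a pair of main vertices is $t=I_*(x,y)\in\{0,\dots,k-1\}$. Its *index* is then $I_t(x,y)$.

Pairs within a sort and pairs of level $k-1$ are non-edges. For a pair $(x,y)$ of level $t\le k-2$ and index $i$, adjacency is defined as follows.

| Type of $(x,y)$ | $xy$ is an edge if and only if |
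|---|---|
| $\mathrm{Read}(f,j)$ | bit $j$ of the symbol $z_t(x,f)_i$ is 1 |
| $\mathrm{Pre}(f,g)$ | $z_t(x,f)$ and $z_t(y,g)$ agree in positions $0,\dots,i$ |
| $\mathrm{Eq}(f,g)$ | $f(x_{t+1})=g(y_{t+1})$ |

### Anchors

Let $m=\lceil\sqrt k\rceil$, so that every element of $\mathbb F_k$ has two digits in base $m$. For each $(t,f,j)\in\{*,0\}\times\mathcal R\times\{1,2\}$, add an *anchor sort* with $n$ vertices. Divide it into $m$ equal classes, labelled by the digits.

A main vertex $x$ is adjacent to an anchor of sort $(t,f,j)$ exactly when the anchor's label is the $j$th digit of $f(x_t)$. Two anchors are adjacent exactly when they have different sorts and the same label.

This completes the definition of $G$. Its set $\mathcal S$ of sorts does not depend on $k$.

## 4. Proof of Proposition 7

Set
$$h=10^7\Delta^3,\qquad\gamma=\frac1{200r},\qquad\beta=\frac{\gamma^3}{40r},\qquad\eta=\frac{\beta}{2\cdot10^4}.$$
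Let $G'$ have at most $\eta n^2/k$ damaged pairs. A *model of* a set $S\subseteq V(G')$ will mean a model of $G'[S]$ in $G$.

Suppose that $S_0$ contains one vertex from each twin class of $G'[S]$. Then $G'[S_0]$ is twin-free, and every model of $S_0$ extends to $S$ by giving twins the same image. So if some set of at most $h$ vertices has no model, we obtain the required $F$, with density zero. We may therefore assume:

**(M)** Every set of at most $h$ vertices of $G'$ has a model.

Blocks, levels and indices always refer to the original construction.

### 4.1. Bad vertices and bad values

Choose a random representative of every anchor class. The expected number of damaged pairs of representatives is at most $\eta m^2/k\le4\eta$. The expected number of main vertices that form a damaged pair with a representative is at most $\eta nm/k\le\eta n$. We can therefore fix representatives with no damaged pair among them and with at most $2\eta n$ such main vertices.

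Let $B$ consist of these main vertices, together with all main vertices that lie in more than $n/(5000k)$ damaged pairs. Then
$$|B|\le(2+10^4)\eta n\le\beta n.$$
All representatives, and all main vertices outside $B$, belong to $G'$.

For $t\in\{*,0,\dots,k-1\}$, let $Z_t$ be the set of $b\in\mathbb F_{p_t}$ such that, in some main sort, a uniformly random vertex satisfies
$$\Pr[x\in B\mid e(x_t)=b]>\gamma.$$
Put $\zeta_t=|Z_t|/p_t$.

Within one sort, the random variables $e(x_t)$ are independent. Hence the functions $\mathbb E[1_B\mid e(x_t)]-\mathbb E1_B$ are projections of $1_B$ onto mutually orthogonal subspaces. Their squared norms sum to at most $\beta$. Since $\beta\le\gamma/2$, Chebyshev's inequality gives
$$\sum_t\zeta_t\le\frac{4r\beta}{\gamma^2}=\frac\gamma{10}.\tag{3}$$

We will construct sets $W_*\subseteq W_0\subseteq\dots\subseteq W_{k-1}$ of main vertices to be discarded. Given $W_t$, define
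$$U_t=\{\text{main vertices outside }B\cup W_t\},$$
$$U_t^+=\{x\in U_t:\text{no coordinate of }\bar x_t\text{ lies in }Z_t\}.$$
Let $W_*=\emptyset$. Let $W_0$ consist of the main vertices for which some coordinate of $\bar x_*$ lies in $Z_*$. Thus $U_0=U_*^+$.

We maintain the following invariant, which holds for $t=0$.

**(T$_t$)** In every main sort, conditionally on any values of $x_t,\dots,x_{k-1}$,
$$\Pr[x\in W_t]\le5(\zeta_*+\zeta_0+\dots+\zeta_{t-1})+\frac{24(|\mathcal R|+1)t}{k^2}.$$

By (3), for large $k$ the right side is at most $\gamma-5\zeta_t$. So (T$_t$) implies, in every main sort,
$$\Pr[x\notin U_t^+]\le2\gamma,\tag{4}$$
$$\Pr[x\notin U_t\mid e(x_t)=b]\le2\gamma\qquad(b\notin Z_t),\tag{5}$$
$$\Pr[x\notin U_t^+\mid e(x_{t+1})=b]\le2\gamma\qquad(t\le k-2,\ b\notin Z_{t+1}).\tag{6}$$
Inequalities (4) and (5) also hold for $t=*$.

### 4.2. Certificates

Consider a statement about the original data of some vertices of $G'$. A *certificate* for it is a set $S\subseteq V(G')$ containing those vertices such that, in every model $\phi$ of $S$, the statement holds for their images. Models restrict to subsets, so a union of certificates certifies all their statements simultaneously.

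A model need not preserve levels. We therefore name levels by reference pairs. By (4) for $t=*$ and Lemma 5(a), for each $t\in\mathbb F_k$ we can fix $a_t,a'_t\in U_0$ with $I_*(a_t,a'_t)=t$. For a model $\phi$ defined on this pair, put
$$t^\phi=I_*(\phi a_t,\phi a'_t).$$

**Convention.** A statement that mentions level $t$ includes $a_t,a'_t$ among its vertices, and is read in a model with $t^\phi$ in place of $t$. The symbol $*$ is left unchanged.

For example, a certificate for "$f(x_t)=g(y_t)$" guarantees that
$$f\big((\phi x)_{t^\phi}\big)=g\big((\phi y)_{t^\phi}\big)\quad\text{in }\mathbb F_{p_{t^\phi}}$$
in each of its models. A certificate for "$(x,y)$ has level $t$" guarantees that $(\phi x,\phi y)$ has level $t^\phi$.

Put $C_*=6$ and $C_t=4000$ for $0\le t\le k-1$. Our main inductive statement is the following.

**(E$_t$)** If $x,y\in U_t$, $f,g\in\mathcal R$ and $f(x_t)=g(y_t)\notin Z_t$, then "$f(x_t)=g(y_t)$" has a certificate of size at most $C_t$.

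To prove (E$_*$), take $x$ and $y$. For $j=1,2$, add the representatives in the anchor sorts $(*,f,j)$ and $(*,g,j)$ labelled by the $j$th digit of the common value. These two representatives are equal or adjacent, and they are adjacent to $x$ and $y$ respectively. None of these pairs is damaged. In any model, both digits of $f((\phi x)_*)$ and $g((\phi y)_*)$ therefore agree.

### 4.3. From equality to arithmetic

**Lemma 8.** Let $t\in\{*,0,\dots,k-1\}$, and assume (E$_t$), (4) and (5). For $x,y,x',y'\in U_t^+$, each of the following statements, if true, has a certificate of size at most $131C_t$:
$$I_t(x,y)=0,\qquad I_t(x,y)=-1,\qquad I_t(x,y)=I_t(x',y'),$$
$$I_t(x,y)+1=I_t(x',y'),\qquad I_t(x,y)\,I_t(x',y')=1.$$

*Proof.* The statement has the form $P(u)=0$, where $P\in\mathcal P$ and $u\in\mathbb F_{p_t}^{20}$ lists the four addresses. Since $\deg P\le4$, its fifth finite difference vanishes. Thus, over every field and for all vectors $u$ and $d$,
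$$P(u)=\Lambda\big(P(u+d),\dots,P(u+5d)\big).\tag{7}$$

Choose $d\in\mathbb F_{p_t}^{20}$ and $c\in\mathbb F_{p_t}^5$ independently and uniformly. Put $c'_j=P(u+jd)+c_j$. In one main sort, choose 27 auxiliary vertices uniformly subject to these conditions:

* block $t$ of $v^l$ begins with $(u_l,d_l)$, for $1\le l\le20$;
* block $t$ of $w^j$ equals $(u+jd,c_j)$, for $1\le j\le5$;
* blocks $t$ of $o$ and $o'$ begin with $c$ and $c'$ respectively.

Each $v^l$ is uniform conditionally on $e(v^l_t)=u_l$, and $u_l\notin Z_t$. Each of the other seven vertices is uniform in the sort. By (4) and (5), each auxiliary vertex lies outside $U_t$ with probability at most $2\gamma$.

The following 131 equalities hold, with all registers evaluated on block $t$:
$$u_l=\xi_1(v^l),\qquad(\xi_1+j\xi_2)(v^l)=\xi_l(w^j),$$
$$\xi_{21}(w^j)=\xi_j(o),\qquad(P+\xi_{21})(w^j)=\xi_j(o'),\qquad\Lambda(o)=\Lambda(o').$$
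Here each $u_l$ is a register of one of $x,y,x',y'$. The last equality follows from (7) and $P(u)=0$.

The 20 values $u_l$ lie outside $Z_t$. Each of the other 111 common values is uniformly distributed. Since $54\gamma+111\gamma<1$, there is a choice for which all auxiliary vertices lie in $U_t$ and all values lie outside $Z_t$. Fix it, and take the union of the 131 certificates given by (E$_t$).

Consider any model of this union. Let $\tilde u$ list the addresses of the images of $x,y,x',y'$, and let $\tilde d$ list the second coordinates of the images of the $v^l$, all in block $t^\phi$. The 131 equalities give
$$\Lambda\big(P(\tilde u+\tilde d),\dots,P(\tilde u+5\tilde d)\big)=0.$$
By (7), $P(\tilde u)=0$. ∎

Applying Lemma 8 with $t=*$ gives three facts about levels.

* **(L1)** If $x,y\in U_0$ and $(x,y)$ has level $t$, this has a certificate of size at most 786.
* **(L2)** Each of $0^\phi=0$ and $(k-1)^\phi=k-1$ has a certificate of size at most 786.
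* **(L3)** For $0\le t\le k-2$, the integer equation $(t+1)^\phi=t^\phi+1$ has a certificate of size at most 1572. In its models, $t^\phi\le k-2$.

For (L3), first certify the equation modulo $k$. Then certify $(t+1)^\phi u^\phi=1$ in $\mathbb F_k$, where $u=(t+1)^{-1}$. This excludes $(t+1)^\phi=0$.

The anchor argument for (E$_*$), applied to the sorts $(0,f,j)$ and combined with (L2), now proves (E$_0$).

Call the statements in Lemma 8 and (L1)–(L3) *basic facts*. Each has a certificate with fewer than $10^6$ vertices. By (M), a union of certificates for at most $10\Delta^3$ basic facts has a model.

### 4.4. The inductive step

Fix $0\le t\le k-2$, assume (T$_t$) and (E$_t$), and put $p=p_t$. Every certificate built in this subsection includes the certificate (L3) for $t$.

The *location* of a main vertex is
$$\omega(x)=(\bar x_*,\bar x_t)\in\Omega=\mathbb F_k^5\times\mathbb F_p^5.$$
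Thus $(x,y)$ has level $t$ and index $i$ exactly when $[\omega(x),\omega(y)]=(t,i)$.

Let $D$ be the set of locations at which, in every main sort, at least half of the vertices belong to $U_t^+$. By (4), its density is at least $1-4r\gamma\ge3/4$. Let $X$ be its exceptional set from Lemma 6.

For $b\in\mathbb F_{p_{t+1}}\setminus Z_{t+1}$, let $D_b$ be the set of locations outside $X$ at which every main sort has a vertex $w\in U_t^+$ with $e(w_{t+1})=b$. By (6), its density is at least $1-2r\gamma-24/k^2\ge3/4$. Let $X_b$ be its exceptional set.

For such $b$, call $(x,f)$ a *$b$-port* if
$$x\in U_t^+,\qquad f(x_{t+1})=b,\qquad\omega(x)\notin X\cup X_b.$$

Form $W_{t+1}$ by adding to $W_t$ every main vertex $x$ that satisfies one of these conditions:

* some coordinate of $\bar x_t$ lies in $Z_t$;
* $\omega(x)\in X$;
* for some register $f$, the value $b=f(x_{t+1})$ lies outside $Z_{t+1}$ and $\omega(x)\in X_b$.

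Conditionally on $x_{t+1},\dots,x_{k-1}$, the location is uniform. The added vertices therefore have conditional probability at most $5\zeta_t+24(|\mathcal R|+1)/k^2$. This proves (T$_{t+1}$).

If $x\in U_{t+1}$ and $f(x_{t+1})=b\notin Z_{t+1}$, then $(x,f)$ is a $b$-port. So it remains to certify equality between any two $b$-ports. Fix $b$, and call them simply *ports*.

**Claim 1 (every bit can still be read).** Let $(x,f)$ be a port. For every $i\in\mathbb F_p$ and $1\le j\le s$, there is $y\in U_t^+$ such that $(x,y)$ is undamaged and has level $t$, index $i$ and type $\mathrm{Read}(f,j)$.

*Proof.* Ignore damage at first. By Lemma 6(a) and the definition of $D$, there are at least $n/(512kp)$ candidates $y$ for each $(i,j)$. These candidate sets are disjoint. Choose a candidate $y_{i,j}$, with $(x,y_{i,j})$ undamaged whenever possible. Since $x\notin B$, at most $512p/5000<p/8$ of the chosen pairs are damaged.

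Define $z'\in\Sigma^{\mathbb F_p}$ by letting bit $j$ of $z'_i$ record the adjacency of $x$ and $y_{i,j}$ in $G'$. Then $z'$ differs from $z_t(x,f)$ in fewer than $p/8$ positions. We show that $z'$ passes every check.

Fix $i$, and put $N=\{\pi_1(i),\dots,\pi_\Delta(i)\}$. This set contains every point reached from $i$ by at most $\ell$ of the six maps. Certify the following:

* all pairs $(x,y_{u,j})$ with $u\in N$ have level $t$;
* for each $u\in N$, the value $I_t(x,y_{u,j})$ does not depend on $j$;
* all true relations $u=0$, $u+1=v$ and $uv=1$ among $u,v\in N$, where each $u$ is expressed as $I_t(x,y_{u,1})$.

Including (L3), this uses at most $2\Delta s+3\Delta^2+1\le10\Delta^3$ basic facts. Hence the union of the certificates has a model $\phi$.

Let $\tilde u\in\mathbb F_{p_{t^\phi}}$ be the common index of the pairs $(\phi x,\phi y_{u,j})$. The map $u\mapsto\tilde u$ respects every step of the six maps that stays within $N$. It therefore sends $\pi_a(i)$ to $\pi_a(\tilde\imath)$ for every $a$.

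Since $\phi$ preserves sorts, adjacency and non-adjacency, the definition of the Read edges gives
$$z'_u=z_{t^\phi}(\phi x,f)_{\tilde u}\qquad(u\in N).$$
The codeword $z_{t^\phi}(\phi x,f)$ passes the check at $\tilde\imath$. Hence $z'$ passes the check at $i$.

Thus $z'\in\mathcal C_p$, and Lemma 4 gives $z'=z_t(x,f)$. So none of the chosen pairs is damaged. ∎

Claim 1 has the following consequence.

**(A)** Let $(x,f)$ and $(y,g)$ be ports. The statement "$z_t(x,f)$ and $z_t(y,g)$ agree at position $I_t(x,y)$" can be certified using $4s$ basic facts together with (L3).

Indeed, for each of the two ports take the $s$ undamaged pairs that read this position. Certify that they have level $t$ and that their indices equal $I_t(x,y)$. The two bit strings are equal in $G'$, so they are equal in every model.

We also need paths between ports. Let $(x,f)$ and $(y,g)$ be ports, let $i\in\mathbb F_p$, and let $K\in\{\mathrm{Pre},\mathrm{Eq}\}$. By Lemma 6(b) for $D_b$ and property (S), there are ports $(w,e)$ and $(w',e)$ such that
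$$(x,w),\qquad(w,w'),\qquad(y,w')$$
all have level $t$ and index $i$, and have types $K(f,e)$, $K(e,e)$ and $K(g,e)$ respectively. Call this a *$K$-path of index $i$*.

**Claim 2 (prefix edges survive).** If $(x,f)$ and $(y,g)$ are ports and $(x,y)$ has level $t$ and type $\mathrm{Pre}(f,g)$, then $xy\in E(G')$.

*Proof.* We use induction on the index $i\in\{0,\dots,p-1\}$, simultaneously for all pairs of ports. Certify that $(x,y)$ has level $t$, and add the certificate (A).

If $i=0$, also certify $I_t(x,y)=0$. The union has a model $\phi$. In it, the pair $(\phi x,\phi y)$ has index 0, and its two words agree at position 0. Hence $\phi x$ and $\phi y$ are adjacent in $G$. Since $\phi$ is a model, $xy\in E(G')$.

If $i>0$, take a Pre-path of index $i-1$ between the ports. Its three pairs are edges of $G'$ by induction. Certify that they have level $t$, and that adding one to each of their indices gives $I_t(x,y)$. We have used at most $4s+8$ basic facts, so there is a model $\phi$.

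Let $\tilde\imath$ be the index of $(\phi x,\phi y)$. By (A), the words $z_{t^\phi}(\phi x,f)$ and $z_{t^\phi}(\phi y,g)$ agree at $\tilde\imath$. If $\tilde\imath>0$, the images of the three path edges show that they also agree in positions $0,\dots,\tilde\imath-1$. In either case $\phi x$ and $\phi y$ are adjacent in $G$, so $xy\in E(G')$. ∎

**Claim 3 (equality edges survive).** If $(x,f)$ and $(y,g)$ are ports and $(x,y)$ has level $t$ and type $\mathrm{Eq}(f,g)$, then $xy\in E(G')$.

*Proof.* Take a Pre-path of index $p-1$. By Claim 2, its pairs are edges of $G'$. Certify that these pairs and $(x,y)$ have level $t$, and that the three path indices equal $-1$.

The union has a model $\phi$. The images of the path edges show that $z_{t^\phi}(\phi x,f)$ and $z_{t^\phi}(\phi y,g)$ agree everywhere. The encoding is injective, so $\phi x$ and $\phi y$ are adjacent in $G$. Hence $xy\in E(G')$. ∎

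Now take any two ports $(x,f)$ and $(y,g)$, and join them by an Eq-path of index 0. Its three pairs are edges of $G'$ by Claim 3. Take the three certificates (L1) for their levels, together with (L3).

In every model of this set, the three edges give equality of the two registers in block $t^\phi+1=(t+1)^\phi$. The set has at most
$$3\cdot786+1572<4000$$
vertices. This proves (E$_{t+1}$).

This last certificate uses only the presence of the three edges in $G'$. It does not include the certificates that established their presence, which is why its size does not grow with $t$.

### 4.5. A rare configuration

By induction, (T$_{k-1}$) and (E$_{k-1}$) hold. By (3) and (5), there are $x,y\in U_{k-1}$ of different sorts with
$$e(x_{k-1})=e(y_{k-1})\notin Z_{k-1}.$$
Let $S$ be the union of a certificate for this equality and a certificate for $(k-1)^\phi=k-1$. Then $|S|\le h$, and every model of $S$ satisfies
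$$e\big((\phi x)_{k-1}\big)=e\big((\phi y)_{k-1}\big),\tag{8}$$
where the subscript now denotes the actual last block.

Keep one vertex from each twin class of $G'[S]$, including $x$ and $y$, and let $F$ be the resulting induced subgraph. Every model of $F$ extends to $S$, and so satisfies (8). A random sort-preserving map satisfies (8) with probability $1/p_{k-1}$. Therefore
$$\operatorname{dens}(F,G)\le1/p_{k-1}\le1/\operatorname{tw}(k).$$
This proves Proposition 7. ∎

## 5. One forbidden graph: proof of Theorem 1(a)

### The graph $H$

List the nonempty twin-free sorted graphs with at most $h$ vertices, up to isomorphism, as $F_1,\dots,F_J$. Put $M=J|\mathcal S|+h+2$ and $N=M+3$. Fix an injection
$$\iota:\{1,\dots,J\}\times\mathcal S\to\{3,\dots,M\}.$$
The ordinary graph $H$ consists of:

* a clique $A=\{c_1,\dots,c_N\}$;
* markers $b_2,\dots,b_M$, where $b_i$ is adjacent exactly to $c_1,\dots,c_i$;
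* disjoint copies of $F_1,\dots,F_J$, where every vertex of sort $\sigma$ in $F_j$ is also joined to $c_{\iota(j,\sigma)}$.

There are no other edges. The graph $H$ does not depend on $k$.

A clique containing a marker has at most $M+1$ vertices, and a clique meeting some $F_j$ has at most $h+1$. So $A$ is the only $N$-clique.

No two vertices of $H$ have the same open neighbourhood. Indeed, two vertices with the same neighbours in $A$ must have the same sort in the same $F_j$, and $F_j$ is twin-free.

### The host graph

Take $G$ from Proposition 7. Call $j$ *rare* if $\operatorname{dens}(F_j,G)\le1/\operatorname{tw}(k)$.

For each rare $j$, let $H_j$ be obtained from $H-V(F_j)$ by replacing every vertex by an independent class of size $n$ and every edge by a complete bipartite graph. Form $\Gamma$ from the disjoint union of $G$ and these $H_j$ by joining each sort $\sigma$ of $G$ completely to the class of $c_{\iota(j,\sigma)}$ in each $H_j$. Then $|\Gamma|\le Kn$, where $K=|\mathcal S|+J|H|$ is a constant.

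### $\Gamma$ has few induced copies of $H$

Let $\psi$ be an induced copy. A clique meeting $G$ has at most $|\mathcal S|$ vertices in $G$ and at most one outside it. Hence $\psi(A)$ lies in one $H_j$. There is then a permutation $\pi$ such that $\psi(c_i)$ lies in the class of $c_{\pi(i)}$.

For $2\le i\le M$, the vertices with exactly $i$ neighbours in $\psi(A)$ are those in the class of $b_i$ in $H_j$. It follows that $\pi$ preserves each set $\{1,\dots,i\}$ in this range. So $\pi$ fixes $3,\dots,M$.

The vertices whose only neighbour in $\psi(A)$ is $\psi(c_{\iota(j,\sigma)})$ are now exactly the vertices of sort $\sigma$ in $G$. Thus $\psi$ restricts to a model of $F_j$ in $G$. Since $j$ is rare, the number of induced copies of $H$ is at most
$$\frac{J}{\operatorname{tw}(k)}\,|\Gamma|^{|H|}.\tag{9}$$

### $\Gamma$ is far from induced-$H$-free

Put $\zeta=\eta/(3|\mathcal S|k)$, and let $\Gamma'$ differ from $\Gamma$ in at most $\zeta n^2$ pairs. Choose a random representative of each class of each $H_j$.

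The expected number of changed pairs of representatives is at most $\zeta$. The expected number of vertices of $G$ that form a changed pair with a representative is at most $\zeta n$. Fix a choice with no changed pair of representatives and at most $2\zeta n$ such vertices.

Remove these vertices from $V(G)$, and let $G'$ be the graph that $\Gamma'$ induces on the rest of $V(G)$. The number of damaged pairs is at most
$$\zeta n^2+2\zeta|\mathcal S|n^2\le\eta n^2/k.$$
By Proposition 7, $G'$ contains an induced sorted copy of $F_j$ for some rare $j$. Together with the representatives in $H_j$, it forms an induced copy of $H$ in $\Gamma'$.

Hence $\Gamma$ is $(c_1/k)$-far from induced-$H$-free, where $c_1=\eta/(3|\mathcal S|K^2)$. Given a small $\varepsilon$, choose a prime $k$ between $c_1/(4\varepsilon)$ and $c_1/\varepsilon$. By (9), $\delta_H(\varepsilon)\le J/\operatorname{tw}(k)$. This proves Theorem 1(a). ∎

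## 6. The upper bound: proof of Theorem 1(b)

In this section $H$ is any graph on $\{1,\dots,h\}$, and the notation is independent of Sections 3–5.

Write $d(X,Y)$ for the proportion of pairs in $X\times Y$ that are adjacent. A pair $(X,Y)$ is *$\gamma$-regular* if $|d(X',Y')-d(X,Y)|\le\gamma$ for all subsets $X'\subseteq X$ and $Y'\subseteq Y$ of relative size at least $\gamma$. We use two standard facts.

**Cylinder regularity** (Duke, Lefmann and Rödl [7]; see also [5, §5]). Let $0<\gamma<1/2$, and let $V_1,\dots,V_m$ be disjoint nonempty vertex sets. Their product can be partitioned into at most
$$L(m,\gamma)=\gamma^{-m^2\gamma^{-5}}$$
cylinders $W_1\times\dots\times W_m$ so that all but a $\gamma$ fraction of the tuples lie in cylinders whose sides are pairwise $\gamma$-regular.

**Counting** (by greedy embedding; compare [1]). Let $\gamma\le(\theta/2)^h/(2h)$, and let $Y_1,\dots,Y_h$ be disjoint and pairwise $\gamma$-regular. Suppose that $d(Y_u,Y_v)\ge\theta$ for edges $uv$ of $H$, and $d(Y_u,Y_v)\le1-\theta$ for non-edges. Then there are at least $2^{-h}(\theta/2)^{\binom h2}\prod_v|Y_v|$ induced copies of $H$.

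Set
$$\theta=\frac\varepsilon{10},\qquad\gamma=\frac{(\theta/2)^h}{2h},\qquad R=4^h,\qquad\alpha=\frac1{4R\,L(R,\gamma)},\qquad\gamma'=\frac{\alpha\gamma}2.$$

Every vertex set $W$ of size at least $R$ contains $h$ disjoint, pairwise $\gamma$-regular sets $W^1,\dots,W^h$ of size at least $\alpha|W|$, whose mutual densities are all at least $1/2$ or all at most $1/2$. To see this, split $W$ into $R$ nearly equal parts. Take a regular cylinder of relative volume at least $1/(2L(R,\gamma))$, and apply Ramsey's theorem to its sides. Fix such a choice for each $W$, and call $W$ *dense* or *sparse* accordingly.

Let $G$ have $n$ vertices and be $\varepsilon$-far from induced-$H$-free. It contains at least one induced copy, so its copy density is at least $n^{-h}$. We may therefore assume that $n$ exceeds any prescribed bound of the form $\operatorname{tw}(O_H(1/\varepsilon))$.

### Entropy increment

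Let $\psi(x)=x\ln x+(1-x)\ln(1-x)$. For a partition $\mathcal V=\{V_1,\dots,V_m\}$ of $V(G)$, put $\mu_i=|V_i|/n$ and
$$\Phi(\mathcal V)=\sum_{i,j}\mu_i\mu_j\,\psi(d(V_i,V_j))\in[-\ln2,0].$$
By convexity, refinement does not decrease the contribution of any pair $(i,j)$.

Start with an equipartition into $\lceil2/\theta\rceil$ parts, so that every part has at most $\theta n$ vertices. Given $\mathcal V$, apply cylinder regularity with parameter $\gamma'$. Let $\mathcal V'$ be the refinement generated by all sides of all cylinders. It has at most $m2^{L(m,\gamma')}$ parts.

If $\Phi(\mathcal V')>\Phi(\mathcal V)+\theta/4$, replace $\mathcal V$ by $\mathcal V'$ and repeat. This stops within $4/\theta$ steps. Each step costs a bounded number of exponentials. At the end, therefore, both $m$ and $L=L(m,\gamma')$ are at most $\operatorname{tw}(O_H(1/\varepsilon))$.

Choose a cylinder $W_1\times\dots\times W_m$ of the final cylinder partition, with probability proportional to its size. A uniform point of this random cylinder is uniform in $V_1\times\dots\times V_m$. Hence, for $i\ne j$,
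$$\mathbb E\,d(W_i,W_j)=d(V_i,V_j).$$
By convexity, $\mathbb E\,\psi(d(W_i,W_j))$ is at most the weighted average of $\psi(d(X,Y))$ over the parts $X\subseteq V_i$ and $Y\subseteq V_j$ of $\mathcal V'$.

Let
$$D(a\|b)=a\ln\frac ab+(1-a)\ln\frac{1-a}{1-b},\qquad D_{ij}=D\big(d(W_i,W_j)\,\|\,d(V_i,V_j)\big).$$
Then $\mathbb E D_{ij}=\mathbb E\,\psi(d(W_i,W_j))-\psi(d(V_i,V_j))$, and so
$$\mathbb E\sum_{i\ne j}\mu_i\mu_jD_{ij}\le\Phi(\mathcal V')-\Phi(\mathcal V)\le\theta/4.$$
Since $\gamma'+1/4+1/4<1$, we can fix a cylinder that has pairwise $\gamma'$-regular sides, has relative volume at least $1/(4L)$, and satisfies
$$\sum_{i\ne j}\mu_i\mu_jD_{ij}\le\theta.\tag{10}$$

### Editing

Call $V_i$ *large* if $|V_i|\ge\theta n/m$. For large parts, $|W_i|\ge\theta n/(4mL)\ge R$. Edit $G$ as follows.

1. Between large parts $V_i$ and $V_j$, remove all edges if $d(W_i,W_j)<2\theta$, and add all edges if $d(W_i,W_j)>1-2\theta$.
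2. Move the at most $\theta n$ vertices of the other parts into one large part. Give them the same neighbours in the remaining large parts as a fixed original vertex of that part.
3. Make each resulting part complete if its set $W_i$ is dense, and independent if $W_i$ is sparse.

The standard inequality $D(a\|b)\ge(\sqrt a-\sqrt b)^2$ gives $b\le2a+2D(a\|b)$. The same holds with $1-a$ and $1-b$ in place of $a$ and $b$. By (10), step 1 changes at most
$$n^2\sum_{i<j}\mu_i\mu_j(4\theta+2D_{ij})\le3\theta n^2$$
pairs. Steps 2 and 3 change only pairs that meet a moved vertex or lie inside an original part. There are at most $2\theta n^2$ of these.

Fewer than $\varepsilon n^2$ pairs have changed, so the edited graph contains an induced copy of $H$. Suppose that its vertex $v$ lies in the part indexed by $i(v)$, and put $Y_v=W_{i(v)}^v$.

These sets satisfy the counting hypotheses in the original graph. Within one part, this follows from step 3. Between different parts, it follows from steps 1 and 2, because subsets of relative size at least $\alpha$ in a $\gamma'$-regular pair form a $\gamma$-regular pair whose density differs by at most $\gamma'\le\theta$.

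The density of induced copies of $H$ in $G$ is therefore at least
$$2^{-h}(\theta/2)^{\binom h2}\left(\frac{\alpha\theta}{4mL}\right)^h\ge\frac1{\operatorname{tw}(O_H(1/\varepsilon))}.$$
This proves Theorem 1(b). ∎

## 7. Testing and graphons

Let $H$ and $\Gamma$ be as in Section 5. Thus $\Gamma$ is $\varepsilon$-far from induced-$H$-free, and its copy density is at most $\delta=J/\operatorname{tw}(k)$, where $k=\Theta(1/\varepsilon)$. Put
$$m=\lfloor(100\delta)^{-1/|H|}\rfloor=\operatorname{tw}(\Theta(1/\varepsilon)).$$
We may take $v=|\Gamma|\ge m$.

Choose independent uniform vertices $u_1,\dots,u_m$ of $\Gamma$. Let $\Gamma_m$ be the graph on $\{1,\dots,m\}$ in which $ij$ is an edge exactly when $u_iu_j\in E(\Gamma)$.

Since the vertices of $H$ have distinct neighbourhoods, every map from $H$ that preserves adjacency and non-adjacency is injective. Hence $\Gamma_m$ is induced-$H$-free with probability at least $1-m^{|H|}\delta\ge0.99$. When it is, so is every blow-up of $\Gamma_m$ by independent sets.

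**Proof of Theorem 2.** For the upper bound, sample $O(1/\delta_H(\varepsilon))$ tuples of $|H|$ vertices and reject if one is an induced copy. Theorem 1(b) bounds the number of queries.

For the lower bound, consider two random graphs on $\{1,\dots,v\}$. The first is a random relabelling of $\Gamma$. The second is the blow-up of $\Gamma_m$ defined by a uniformly random map $\{1,\dots,v\}\to\{1,\dots,m\}$. A tester accepts the first with probability at most $1/3$, and the second with probability at least $0.99\cdot2/3$.

An algorithm making $q$ queries touches at most $2q$ vertices. Reveal the vertex of $\Gamma$ underlying each one when it is first touched. Both experiments can be coupled with the experiment that uses independent uniform vertices of $\Gamma$. The couplings fail with probability at most $2q^2/v$ and $2q^2/m$ respectively, even if the queries are adaptive.

The two acceptance probabilities thus differ by at most $4q^2/m$. Hence $q\ge\sqrt m/4=\operatorname{tw}(\Omega(1/\varepsilon))$. ∎

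**Proof of Corollary 3.** We use the following facts from [14], where $W_G$ denotes the graphon of a graph $G$.

* $\mathcal R_H$ is the set of limits of induced-$H$-free graphs (Proposition 3.9(a)).
* If $G$ is $\varepsilon$-far from induced-$H$-free, then $d_1(W_G,\mathcal R_H)\ge\varepsilon$ (Proposition 3.13(a)).
* An $m$-vertex sample from a graphon is within cut distance $10/\sqrt{\log m}$ of it, with probability at least $1-e^{-m^2/(2\log m)}$ (Theorem 2.4).
* The unlabelled $L_1$ distance is lower semicontinuous under convergence in cut distance (Lemma 2.11).

Some outcome of $\Gamma_m$ is both induced-$H$-free and within cut distance $10/\sqrt{\log m}$ of $\Gamma$. Its graphon lies in $\mathcal R_H$, since its blow-ups are induced-$H$-free. Thus
$$d_\square(W_\Gamma,\mathcal R_H)\le\frac{10}{\sqrt{\log m}},\qquad d_1(W_\Gamma,\mathcal R_H)\ge\varepsilon.$$
It follows that $\varepsilon'\le1/\operatorname{tw}(\Omega(1/\varepsilon))$.

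Conversely, suppose that $d_\square(W,\mathcal R_H)<\delta_H(\varepsilon/4)/|H|^2$. The induced density of $H$ is $\binom{|H|}2$-Lipschitz in the cut norm, so its value at $W$ is less than $\delta_H(\varepsilon/4)$.

In any graph sequence converging to $W$, all sufficiently late terms $G$ can therefore be made induced-$H$-free with fewer than $\varepsilon|G|^2/4$ changes. Pass to a convergent subsequence of the edited graphs. Lower semicontinuity gives $d_1(W,\mathcal R_H)\le\varepsilon/2$. By Theorem 1(b), $\varepsilon'\ge1/\operatorname{tw}(O(1/\varepsilon))$. ∎
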